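\documentclass{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\gof}{\mathrm{gof}}
\newcommand{\est}{\mathrm{est}}
\newcommand{\mmse}{\mathrm{mmse}}
\newcommand{\Poi}{\mathrm{Poi}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\Var}{\mathrm{Var}}
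\newcommand{\Cov}{\mathrm{Cov}}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title{Universality of the Gaussian sequence model for testing and estimation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compare $n$ independent samples from a density $f$ with the Gaussian sequence model whose mean is the coefficient sequence of $f$. We assume only that $0<a\le f\le b$; the class of densities and the sample space are arbitrary. Every test, and every estimator under an $L^p$ loss, in either model has a counterpart in the other whose sample size, and whose risk at every $f$, are larger by at most constant factors. Thus a bounded density class has, up to constants, the same goodness-of-fit complexity, estimation rate and likelihood-free hypothesis testing (LFHT) region as its Gaussian sequence model. Arbitrary metric losses transfer up to logarithmic factors. For H\"older classes of any positive smoothness, decision problems with finitely many actions reduce to local Gaussian models with a factor $1+o(1)$ in sample size, although Le Cam equivalence fails at smoothness $1/2$ and below.
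\end{abstract}

\tableofcontents

\section{Introduction}

Much of non-parametric statistics has been developed twice. In the \emph{density model} one observes $n$ independent samples from an unknown density $f$ in a class $\cF$. In the \emph{Gaussian sequence model} one observes $n$ independent samples from $\mathcal N(\theta,I_\infty)$ with $\theta$ in a set $\Gamma\subset\ell_2$. The second model is much easier to analyze. It is invariant under rotations and translations, and rescaling $\Gamma$ only rescales $n$. Every question about it is therefore a question about the Euclidean geometry of $\Gamma$, and general theorems are usually proved there first.

A recent example is the work of Jia and Polyanskiy \cite{JP25} on the relation $n_\est\asymp\epsilon^2n_\gof^2$ between the sample complexities of estimation and goodness-of-fit testing at accuracy $\epsilon$. Gerber and Polyanskiy \cite{GP24} had observed this relation in several classes. In \cite{JP25} one half of it is proved, up to logarithms, for orthosymmetric convex $\Gamma$, the other half is shown to fail, and the LFHT regions of $\ell_p$ bodies are determined. These results concern the Gaussian model only, a choice that the authors motivate by its universality.

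The theorem behind this universality is Le Cam equivalence \cite{Nus96,BL96}, and its range is narrow. On $[0,1]$ it holds for H\"older smoothness above $1/2$ and is false otherwise \cite{BZ98}. On an alphabet of size $k$ the bound of \cite{Car02} requires $n\gg k^2$, while testing is most interesting when $n\ll k$. It is also an additive approximation, so it says nothing about very small error probabilities.

Yet the answers in the two models keep agreeing far outside this range. Uniformity testing on $k$ letters and testing a $k$-dimensional Gaussian mean both take $\sqrt k/\epsilon^2$ samples \cite{Pan08,Bar02}. Estimation over convex classes is governed by the same local entropy equation in both models \cite{Ney23,SN22}. The LFHT trade-off is the same for smooth densities, bounded discrete distributions and Gaussian ellipsoids \cite{GP24}. Each of these coincidences was established by solving the problem in both models. We show that they are instances of one theorem, which needs neither smoothness nor convexity.

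The reason can be seen in one step of Bayesian updating. Let $\bar f$ be the current posterior mean of $f$, and let $c(x)$ be the posterior covariance between $f(x)$ and a real quantity of interest $T$. The expected posterior variance of $T$ decreases, per additional sample, at the rate
\begin{equation}\label{eq:rates}
\int\frac{c^2}{\bar f}\,d\mu\quad\text{in the density model},\qquad \int c^2\,d\mu\quad\text{in the Gaussian model},
\end{equation}
where $\mu$ is the reference measure. If $a\le f\le b$, the ratio of these rates lies in $[1/b,1/a]$, whatever the posterior is. We integrate this comparison without any loss that grows with $n$ or with the size of the class.

\subsection{Our Contribution}

Let $\sD_n$ be the density model with $n$ samples, and let $\sG_t$ be the Gaussian sequence model with $t$ samples and mean equal to the coefficient sequence of $f$. Let $\cF$ be any class of densities with $0<a\le f\le b$.

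Our first result (Theorems~\ref{thm:compare} and~\ref{thm:transfer}) implies that for every $n\ge1$
\begin{equation}\label{eq:main}
R(\sG_{n/a^2})\ \lesssim\ R(\sD_n)\ \lesssim\ R(\sG_{n/b})
\end{equation}
with universal constants. Here $R$ is the minimax error probability in an arbitrary composite testing problem, or the minimax $L^p$ risk, $1\le p<\infty$, of estimating an arbitrary function of $f$, linear or not. The comparison holds for whole risk functions, at every $f$. It therefore carries over adaptive estimators, oracle inequalities and high-confidence tests.

It follows that $n_\gof$, $n_\est$ and the LFHT region of a bounded density class are those of a Gaussian sequence model (Corollary~\ref{cor:lfht}). In particular, the results of \cite{JP25} become results about densities, and characterizing $n_\gof$ for bounded densities reduces to characterizing it for Gaussian means. The density model also inherits the symmetries of the Gaussian one: the complexity of a testing problem depends, up to constants, only on the $L^2$ distances between the densities (Corollary~\ref{cor:isometry}). For an arbitrary metric loss we prove the comparison up to logarithmic factors (Theorem~\ref{thm:metric}). We do not know whether these factors are needed.

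Our second result concerns sharp constants (Theorem~\ref{thm:finite}). Suppose that $|f-1|\le\eta$, and consider a decision rule with $M$ possible outputs in the Gaussian model or in the Poissonized density model. Its output distribution can be reproduced in the other model, uniformly in $f$, with
\begin{equation}\label{eq:sharp}
\text{total variation error }O\big(\sqrt{\eta\log M}\big)\quad\text{and sample size multiplied by }1+O\big(\sqrt{\eta\log M}\big),
\end{equation}
whenever $\eta\log M$ is small. This gives a form of Nussbaum's theorem that holds for every positive smoothness and in every dimension (Corollary~\ref{cor:compact}).

All transferred procedures come from a minimax theorem. We make no claim about their computational cost.

\subsection{Related Works}

\emph{Asymptotic Equivalence: } Nussbaum \cite{Nus96} proved that the density model is asymptotically equivalent to white noise with drift $\sqrt f$, and Brown and Low \cite{BL96} treated regression. Weaker Besov conditions, still at smoothness $1/2$, appear in \cite{BCLZ04}. Rates for the Le Cam distance are given in \cite{RS18}, and multinomial experiments are treated in \cite{Car02}. These results compare all decision problems at equal sample sizes. We allow a change in sample size and restrict the decision problems. Section~\ref{sec:counter} shows that some restriction is necessary. Comparison through problems with $M$ actions is the $M$-deficiency of Torgersen \cite{Tor91}.

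\emph{Comparison of Channels: } The order in Definition~\ref{def:order} is, for $K=1$, the less noisy order of K\"orner and Marton \cite{KM77} in its $\chi^2$ form \cite{MP18}. Its tensorization is proved by replacing one factor at a time \cite{PW17}, and Polyanskiy and Wu \cite{PW20} used it to compare reconstruction problems on graphs with erasure models. This is the closest earlier work to our proof of Theorem~\ref{thm:compare}, which applies the same replacement to infinitesimal portions of the sample size. The rates \eqref{eq:rates} are relatives of the derivative formulas for Gaussian and Poisson channels \cite{GSV05,GSV08}.

\emph{Channel Universality: } In low-rank matrix models the limiting mutual information depends on the noise only through its Fisher information \cite{DAM17,KXZ16}. Kunisky \cite{Kun24} proves a similar universality for low-degree testing. The smooth maximum in the proof of Theorem~\ref{thm:finite} is a standard device in Lindeberg arguments \cite{Cha05}. Such arguments usually add up third-order errors. We absorb them into the second-order term at the price of a slightly larger sample, so nothing accumulates.

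\emph{Testing and Estimation: } We refer to \cite{IS03,Bar02,JP25} for testing in the Gaussian sequence model and to \cite{GP24,KPS26} for LFHT. For linear functionals over convex classes, the same kind of modulus of continuity is known to determine the risk in both models; see \cite{PW19} and the references there.

\subsection{Organization}
Section~\ref{sec:prelim} defines the experiments and the order between them. Section~\ref{sec:const} states the results up to constant factors, and Section~\ref{sec:sharp} those with sharp constants. The proofs are in the appendices.

\subsection{Notations}
We write $[M]=\{1,\dots,M\}$, and $\Poi(t)$ for a Poisson variable with mean $t$. Logarithms are natural. The symbols $\lesssim$, $\gtrsim$ and $\asymp$ hide universal constants unless stated otherwise. The product $\sV\otimes\sW$ is the experiment in which the observations of $\sV$ and $\sW$ are both made, independently given the parameter.

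\section{Preliminaries and notation}\label{sec:prelim}

\textbf{Bounded Density Classes. } Let $(\cX,\mu)$ be a probability space with $L^2(\mu)$ separable. Throughout, $\cF$ is a set of probability densities with respect to $\mu$ such that
\[
a\le f\le b\quad\text{for all }f\in\cF,\qquad\text{where } 0<a<1<b .
\]
We say so explicitly when $a=0$ is allowed. Since $\mu$ is arbitrary, this is a bound on likelihood ratios. On $[k]$ with uniform $\mu$ it says that all probabilities lie in $[a/k,b/k]$.

\vspace{0.2cm}
\textbf{Three Experiments. } Fix an orthonormal basis $(\phi_i)$ of $L^2(\mu)$. For an integer $n\ge1$ and a real $t>0$, define the following experiments with parameter $f\in\cF$.
\begin{itemize}
\item $\sD_n$: observe $n$ independent samples from $f$.
\item $\sP_t$: observe $\Poi(t)$ independent samples from $f$, that is, a Poisson process of intensity $tf\,d\mu$.
\item $\sG_t$: observe $Y_i=\langle f,\phi_i\rangle+Z_i/\sqrt t$ for all $i$, where the $Z_i$ are independent standard normals.
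\end{itemize}
For integer $t$, the experiment $\sG_t$ is the sample mean of $t$ observations in the Gaussian sequence model with $\Gamma=\{(\langle f,\phi_i\rangle)_i:f\in\cF\}$. By sufficiency, $\sP_s\otimes\sP_t$ is equivalent to $\sP_{s+t}$, and $\sG_s\otimes\sG_t$ to $\sG_{s+t}$. All these experiments and their finite products are dominated. Procedures may be randomized.

\vspace{0.2cm}
\textbf{Comparison of Experiments. } A \emph{finite prior} is a distribution $\pi$ on a finite set $\Theta$, together with a map from $\Theta$ to the parameter set. The map need not be injective. For $T:\Theta\to\RR$ and an experiment $\sE$ with observation $Y$, put
\[
\mmse(\pi,T,\sE)=\EE\big(T(\theta)-\EE[T(\theta)\mid Y]\big)^2,\qquad\theta\sim\pi .
\]
\begin{definition}\label{def:order}
For experiments with a common parameter set and $K\ge1$, we write $\sV\preceq_K\sW$ if
\[
\mmse(\pi,T,\sW)\le K\cdot\mmse(\pi,T,\sV)\qquad\text{for every finite prior $\pi$ and every $T$.}
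\]
\end{definition}
The relation is transitive, with the constants multiplied. It also satisfies
\begin{equation}\label{eq:tensor}
\sV\preceq_K\sW\quad\Longrightarrow\quad\sV\otimes\sE\preceq_K\sW\otimes\sE ,
\end{equation}
as one sees by applying the definition to the posterior given $\sE$ and averaging.

\vspace{0.2cm}
\textbf{Testing Problems. } An \emph{$r$-sample testing problem} is a pair of disjoint sets $H_0,H_1\subseteq\cF^r$. The parameter is $(f_1,\dots,f_r)$, and one observes $\sD_{n_i}$, or $\sG_{n_i}$, independently for each $f_i$. The sizes $(n_1,\dots,n_r)$ are \emph{feasible} if some test errs with probability at most $1/4$ at every point of $H_0\cup H_1$. Given a norm and $\epsilon>0$, the main examples are the following.
\begin{itemize}
\item Goodness-of-fit: $H_0=\{1\}$ and $H_1=\{f:\|f-1\|\ge\epsilon\}$.
\item Two-sample testing: $H_0=\{(f,f)\}$ and $H_1=\{(f,g):\|f-g\|\ge\epsilon\}$.
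\item LFHT: $H_0=\{(f,g,f):\|f-g\|\ge\epsilon\}$ and $H_1=\{(f,g,g):\|f-g\|\ge\epsilon\}$, with sizes $(n,n,m)$.
\end{itemize}

\vspace{0.2cm}
\textbf{Estimation Problems. } An \emph{$L^p$ target}, $1\le p<\infty$, is a map $T$ from the parameter set into a separable space $L^p(\nu)$, with $\nu$ $\sigma$-finite, whose range is relatively weakly compact. For $p>1$ this only means that the range is bounded. Examples are $T(f)=f$ in any $L^p(\mu)$, $T(f)=\sqrt f$ in $L^2(\mu)$, and any bounded real functional of $f$. We write $n_\est(\epsilon)$ for the least integer $n$ at which some estimator satisfies $\sup_f\EE_f\|\hat f-f\|_2^2\le\epsilon^2$.

\section{Testing and Estimation up to Constant Factors}\label{sec:const}

\subsection{Counter Examples}\label{sec:counter}

Three examples explain the form of our results. For the first two, let $\mu$ be uniform on $[k]\times\{\pm1\}$ and consider
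\begin{equation}\label{eq:cube}
f_\sigma(i,s)=1+\tfrac12s\sigma_i,\qquad\sigma\in\{\pm1\}^k .
\end{equation}
First, the Gaussian model cannot simulate the density model, even with a constant factor more samples.

\begin{proposition}\label{prop:counter}
For the class \eqref{eq:cube}, consider the task of naming a pair $(i,s)$ with $s=\sigma_i$. In $\sD_1$ it can be done with probability $3/4$ for every $\sigma$. If it can be done in $\sG_t$ with probability at least $5/8$ for every $\sigma$, then $t\gtrsim k/\log(2k)$.
\end{proposition}
The proof is in Appendix~\ref{app:cor}.

Second, the Gaussian mean has to be $f$, and not $\sqrt f$ as in \cite{Nus96}. Distinguishing $f=1$ from the class \eqref{eq:cube} takes order $\sqrt k$ samples \cite{Pan08}. But $\int\sqrt{f_\sigma}\,d\mu$ is a constant less than one, so in the Gaussian model with mean $\sqrt f$ a bounded number of samples is enough.

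Third, the lower bound $a>0$ cannot be dropped in general. Let $f$ be uniform on $[0,1/2]$, and let $g$ be obtained from $f$ by spreading mass $\epsilon$ uniformly over $[1/2,1]$. Testing $f$ against $g$ takes order $1/\epsilon$ samples in the density model and order $1/\epsilon^2$ in the Gaussian model.

\subsection{Two-sided Comparison for Bounded Densities}

The basic inequality is the following.

\begin{theorem}\label{thm:compare}
For every class $\cF$ with $a\le f\le b$, every $t>0$ and every integer $n\ge1$,
\[
\sG_{t/b}\ \preceq_1\ \sP_t\ \preceq_1\ \sG_{t/a}\qquad\text{and}\qquad\sG_{n/b}\ \preceq_2\ \sD_n\ \preceq_2\ \sG_{n/a^2}.
\]
In both chains the left relation also holds when $a=0$.
\end{theorem}
Appendix~\ref{app:compare} contains the proof.

\begin{remark}
The factors $1/a$ and $1/b$ in the first chain cannot be improved. Take two densities that differ only on a set where both are close to $a$, or both close to $b$, and let $t\to0$ in Lemma~\ref{lem:short}.
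\end{remark}

The order $\preceq_K$ is defined through Bayesian quadratic risks. The next theorem shows that it controls frequentist risk functions for testing and for all $L^p$ losses. Together with Theorem~\ref{thm:compare} it gives \eqref{eq:main}.

\begin{theorem}\label{thm:transfer}
Let $\sV\preceq_K\sW$ be dominated experiments with parameter set $\Omega$.
\begin{enumerate}[label=(\alph*)]
\item Let $H_0,H_1\subseteq\Omega$ be disjoint. For every test $\psi$ in $\sV$ there is a test $\psi'$ in $\sW$ such that
\[
\PP_\omega(\psi'\ne i)\le2K\cdot\PP_\omega(\psi\ne i)\qquad\text{for all }\omega\in H_i,\ i\in\{0,1\}.
\]
\item Let $T$ be an $L^p$ target. For every estimator $\hat T$ in $\sV$ there is an estimator $\hat T'$ in $\sW$ such that
\[
\EE_\omega\|\hat T'-T(\omega)\|_p^p\le20K\cdot3^p\cdot\EE_\omega\|\hat T-T(\omega)\|_p^p\qquad\text{for all }\omega\in\Omega .
\]
For $p=2$ the constant $20K\cdot3^p$ can be replaced by $K$.
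\end{enumerate}
\end{theorem}
The proof is in Appendix~\ref{app:transfer}. After taking $p$-th roots, the constant in (b) is at most $60K$ for every $p$. Between $\sP_t$ and the Gaussian model, quadratic risks transfer with no loss at all.

\subsection{Goodness-of-Fit, Estimation and LFHT}

We now specialize to the quantities studied in \cite{GP24,JP25}. The three corollaries below are proved in Appendix~\ref{app:cor}.

\begin{corollary}\label{cor:lfht}
Consider any $r$-sample testing problem with $r\le3$.
\begin{enumerate}[label=(\alph*)]
\item If $(n_i)$ is feasible in the Gaussian model, then $(\lceil35bn_i\rceil)$ is feasible in the density model. This also holds when $a=0$.
\item If $(n_i)$ is feasible in the density model, then $(35n_i/a^2)$ is feasible in the Gaussian model.
\end{enumerate}
Moreover, with superscripts indicating the model,
\[
n_\est^{\sD}(\sqrt2\epsilon)\le\lceil b\,n_\est^{\sG}(\epsilon)\rceil\qquad\text{and}\qquad n_\est^{\sG}(\sqrt2\epsilon)\le\lceil n_\est^{\sD}(\epsilon)/a^2\rceil .
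\]
\end{corollary}

For convex classes, such as the smooth and the bounded discrete classes of \cite{GP24}, the lower bound on $f$ is unnecessary.

\begin{corollary}\label{cor:convex}
Let $\cF$ be convex, with $1\in\cF$ and $0\le f\le b$. Consider goodness-of-fit, two-sample testing or LFHT, with separation in any norm. If $(n_i)$ is feasible in the density model at separation $\epsilon/2$, then $(35n_i)$ is feasible in the Gaussian model at separation $\epsilon$.
\end{corollary}

The next statement does not mention Gaussians.

\begin{corollary}\label{cor:isometry}
Let $\cF$ and $\cF'$ be classes of densities with values in $[a,b]$, possibly on different sample spaces. Let $\lambda>0$, and let $\iota:\cF\to\cF'$ satisfy $\|\iota f-\iota g\|_2=\lambda\|f-g\|_2$ for all $f,g$. Fix disjoint $H_0,H_1\subseteq\cF$. Every test based on $n$ samples from $f$ can be replaced by a test based on $\lceil bn/(a\lambda)^2\rceil$ samples from $\iota f$ whose error probability at each $f\in H_0\cup H_1$ is at most $8$ times larger.
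\end{corollary}

For instance, take $\iota f=1+\lambda(f-1)$ with $\lambda\le1$. This means that each sample is genuine with probability $\lambda$ and is otherwise drawn from $\mu$, and the statistician is not told which. Applying the corollary to $\iota$ and to its inverse shows that this dilution multiplies the complexity of every testing problem by order $\lambda^{-2}$, with constants depending only on $a$ and $b$.

\begin{remark}
Here is an LFHT region obtained by transfer. For $\alpha>0$ let
\[
\cF=\Big\{1+\sum_{i\ge1}\theta_i\sqrt2\cos(\pi ix)\ :\ \sum_{i\ge1}i^\alpha|\theta_i|\le\tfrac13\Big\},\qquad x\in[0,1].
\]
Then $\frac12\le f\le\frac32$, and $\Gamma$ is an $\ell_1$ body. By Corollary~\ref{cor:lfht} and the theorems on $\ell_p$ bodies in \cite{JP25}, the LFHT region of $\cF$ under $L^2$ separation is
\[
m\gtrsim\epsilon^{-2},\qquad n\gtrsim\epsilon^{-\frac{8\alpha+4}{4\alpha+1}},\qquad m\,n^{1+\frac1{2\alpha}}\gtrsim\epsilon^{-4-\frac2\alpha},
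\]
up to logarithmic factors and constants depending on $\alpha$. For $\alpha\le1/2$ this class lies outside the range of \cite{Nus96}.
\end{remark}

\subsection{Arbitrary Metric Losses}

Let $T$ map $\cF$ into a separable metric space with distance $d$, and put $R(\sE)=\inf_{\hat T}\sup_f\EE_f\,d(\hat T,T(f))$. This includes sup-norm, operator-norm and Wasserstein losses.

\begin{theorem}\label{thm:metric}
Suppose that $T(\cF)$ has diameter $\Delta$ and contains an $\epsilon$-net of size $N$. Let $J\ge1$ be an integer with $2^J\ge(\Delta/\epsilon)^2\log N$. Then
\[
R(\sG_{n/b})<\epsilon\ \Longrightarrow\ R(\sD_{Jn})\le4(J+1)\epsilon,\qquad\quad
R(\sD_n)<\epsilon\ \Longrightarrow\ R(\sG_{Jn/a^2})\le4(J+1)\epsilon .
\]
\end{theorem}
See Appendix~\ref{app:metric} for the proof. If $\Delta$ is bounded and $\log N$ is polynomial in $1/\epsilon$, then $J=O(\log(1/\epsilon))$. In that case the two models have the same rate exponent under every metric loss.

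\section{Asymptotic Equivalence without Smoothness}\label{sec:sharp}

The results above lose constant factors. We now remove these factors for densities that are close to the reference measure, and then localize.

\subsection{Decision Problems with Finitely Many Actions}

\begin{theorem}\label{thm:finite}
Let $M\ge2$ and $t,\gamma>0$. Let $(\sV,\sW)$ be either $(\sP_t,\ \sG_{te^\gamma/a})$ or $(\sG_{te^{-\gamma}/b},\ \sP_t)$. For every rule $\psi$ in $\sV$ with values in $[M]$ there is a rule $\psi'$ in $\sW$ such that
\[
\sup_{f\in\cF}\TV\big(\mathrm{Law}_f(\psi),\mathrm{Law}_f(\psi')\big)\le\frac{(b-a)\log M}{2a\gamma}.
\]
\end{theorem}
The proof is given in Appendix~\ref{app:finite}. The bound involves neither $t$ nor the sample space, and $\cF$ may consist of all densities with values in $[a,b]$. Taking $a=1-\eta$, $b=1+\eta$ and $\gamma=\sqrt{\eta\log M}$ gives \eqref{eq:sharp}.

\begin{remark}
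For fixed $a$, $b$ and a fixed total variation error, the theorem inflates the sample size by a power of $M$. Proposition~\ref{prop:counter}, in which $M=2k$, shows that some power of $M$ is necessary.
\end{remark}

\subsection{Compact Classes}

For $f_0\in\cF$, let $\sG_t^{f_0}$ be the Gaussian sequence model built from the reference measure $f_0\,d\mu$ and the densities $f/f_0$. On $[0,1]$ it is the white noise model $dY=f\,dx+\sqrt{f_0/t}\,dW$. Given a loss $\ell:\cF\times[M]\to[0,1]$, let $R_n$ be the minimax risk of $\sD_n$ over $\cF$, and put
\[
R^{\mathrm{loc}}_t(\eta)=\sup_{f_0\in\cF}\ \Big(\text{minimax risk of }\sG_t^{f_0}\text{ over }\{f\in\cF:|f/f_0-1|\le\eta\}\Big).
\]

\begin{corollary}\label{cor:compact}
Let $\cF$ be relatively compact in $L^\infty(\mu)$, with $f\ge a>0$. Fix $M\ge2$ and $\delta\in(0,1)$. For every sufficiently small $\eta>0$ there is $n_0$ such that, for all $n\ge n_0$ and all losses $\ell:\cF\times[M]\to[0,1]$,
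\[
R^{\mathrm{loc}}_{(1+\delta)n}(\eta)-\delta\ \le\ R_n\ \le\ R^{\mathrm{loc}}_{(1-\delta)n}(\eta)+\delta .
\]
\end{corollary}
This is proved in Appendix~\ref{app:compact}. By the Arzel\`a--Ascoli theorem it applies to densities bounded away from zero in a H\"older ball on $[0,1]^d$, for every positive smoothness and every $d$. Since $n_0$ does not depend on $\ell$, the loss may vary with $n$, as it does in testing against shrinking alternatives.

\newpage
\appendix

\section{Analysis of the Density and Gaussian Models}

\subsection{The Interpolation Lemma}

In this subsection $a=0$ is allowed. Fix a finite set $\Theta$, densities $(f_\theta)_{\theta\in\Theta}$ bounded by $b$, a map $T:\Theta\to\RR^M$ and a function $S\in C^3(\RR^M)$. For a distribution $\rho$ on $\Theta$ and an experiment $\sE$ with observation $Y$, put
\[
Q(\rho,\sE)=\EE\,S\big(\EE[T(\theta)\mid Y]\big),\qquad\theta\sim\rho .
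\]
Define also
\[
z=\sum_\theta\rho_\theta T(\theta),\qquad\bar f=\sum_\theta\rho_\theta f_\theta,\qquad c(x)=\sum_\theta\rho_\theta\big(T(\theta)-z\big)f_\theta(x)\in\RR^M,
\]
so that $c(x)=\Cov_\rho(T(\theta),f_\theta(x))$, and
\begin{align*}
L_{\sP}(\rho)&=\int\bar f\,\Big[S\Big(z+\frac c{\bar f}\Big)-S(z)-\Big\langle\nabla S(z),\frac c{\bar f}\Big\rangle\Big]\,d\mu,\\
L_{\sG}(\rho)&=\frac12\int\nabla^2S(z)[c,c]\,d\mu .
\end{align*}
Where $\bar f=0$ we have $c=0$, and the first integrand is taken to be zero.

\begin{lemma}\label{lem:short}
As $h\to0$, uniformly in $\rho$,
\[
Q(\rho,\sP_h)=S(z)+hL_{\sP}(\rho)+O(h^2),\qquad Q(\rho,\sG_h)=S(z)+hL_{\sG}(\rho)+O(h^{3/2}).
\]
The implied constants may depend on $\Theta$, $T$, $S$ and $b$.
\end{lemma}
\begin{proof}
Every posterior mean of $T$ lies in the convex hull of $T(\Theta)$, where $S$ and its first three derivatives are bounded.

\textbf{Poisson model. } With probability $e^{-h}$ there is no sample, and the posterior mean is $z$. With probability $he^{-h}$ there is exactly one sample $x$. It has density $\bar f$, and the posterior mean is then $z+c(x)/\bar f(x)$. The remaining cases have probability $O(h^2)$. Hence
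\[
Q(\rho,\sP_h)=S(z)+h\int\bar f\,\big[S(z+c/\bar f)-S(z)\big]\,d\mu+O(h^2).
\]
Each $f_\theta$ integrates to one, so $\int c\,d\mu=0$, and the integral above equals $L_{\sP}(\rho)$.

\textbf{Gaussian model. } For $g\in L^2(\mu)$ let $\xi(g)=\sum_i\langle g,\phi_i\rangle Z_i$. If the true index is $\theta^*$, the log-likelihood ratio of $\theta$ against the zero mean is
\[
\ell_\theta=\sqrt h\,\xi(f_\theta)+h\langle f_\theta,f_{\theta^*}\rangle-\tfrac h2\|f_\theta\|_2^2 .
\]
The posterior mean is $z'=\sum_\theta\rho_\theta e^{\ell_\theta}T(\theta)/\sum_\theta\rho_\theta e^{\ell_\theta}$. As a function of $\ell\in\RR^\Theta$, it has first and second derivatives bounded uniformly in $\rho$ and $\ell$. Its differential at $\ell=0$ is $\ell\mapsto\sum_\theta\rho_\theta(T(\theta)-z)\ell_\theta$. With $\Xi=\max_\theta|\xi(f_\theta)|$, we get for $h\le1$
\[
z'-z=\sqrt h\,\xi(c)+O\big(h(1+\Xi^2)\big).
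\]
Here $\xi(c)\in\RR^M$ is a centered Gaussian vector with covariance $\int cc^\top d\mu$, and $\Xi$ has finite moments of all orders. Since $\EE z'=z$, Taylor's formula gives
\[
\EE S(z')-S(z)=\tfrac12\EE\,\nabla^2S(z)[z'-z,z'-z]+O(\EE|z'-z|^3)=hL_{\sG}(\rho)+O(h^{3/2}).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:interp}
Let $\kappa>0$. If $L_{\sP}(\rho)\le\kappa L_{\sG}(\rho)$ for every distribution $\rho$ on $\Theta$, then $Q(\pi,\sP_t)\le Q(\pi,\sG_{\kappa t})$ for every $\pi$ and every $t>0$. The same holds with both inequalities reversed.
\end{lemma}
\begin{proof}
Let $h=t/N$ and $\sE_j=\sP_h^{\otimes j}\otimes\sG_{\kappa h}^{\otimes(N-j)}$ for $0\le j\le N$. By sufficiency, $Q(\pi,\sE_N)=Q(\pi,\sP_t)$ and $Q(\pi,\sE_0)=Q(\pi,\sG_{\kappa t})$. The experiments $\sE_j$ and $\sE_{j-1}$ have $N-1$ factors in common. Let $\rho$ be the posterior given these factors. Then Lemma~\ref{lem:short} gives
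\[
Q(\pi,\sE_j)-Q(\pi,\sE_{j-1})=\EE\big[Q(\rho,\sP_h)-Q(\rho,\sG_{\kappa h})\big]=h\,\EE\big[L_{\sP}(\rho)-\kappa L_{\sG}(\rho)\big]+O(h^{3/2}).
\]
Sum over $j$. The errors add up to $O(Nh^{3/2})$, which tends to zero as $N\to\infty$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:compare}}\label{app:compare}

We first show that Poissonization costs only a multiplicative factor in risk.

\begin{lemma}\label{lem:depoisson}
Fix any nonnegative loss.
\begin{enumerate}[label=(\alph*)]
\item For every rule in $\sP_n$ there is a rule in $\sD_n$ whose risk at each parameter is at most twice as large. This also holds when $a=0$.
\item For every rule in $\sD_n$ there is a rule in $\sP_{n/a}$ whose risk at each parameter is at most twice as large.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Draw $N$ from the law of $\Poi(n)$ conditioned on being at most $n$, and apply the given rule to the first $N$ samples. The risk grows by a factor of at most $1/\PP(\Poi(n)\le n)$. This is at most $2$, because $n$ is a median of $\Poi(n)$.

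(b) Let $N\sim\Poi(n/a)$ be the number of samples. If $N\ge n$, apply the given rule to the first $n$ of them. Otherwise add $n-N$ independent points from $\mu$ and apply the rule to the result. Since $1\le f/a$, given $N$ the risk grows by a factor of at most $a^{-(n-N)_+}$. Finally,
\[
\EE\,a^{-(n-N)_+}\le1+a^{-n}\,\EE a^N=1+\exp\Big(n\log\frac1a-n\,\frac{1-a}a\Big)\le2 ,
\]
because $\log x\le x-1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:compare}]
Fix a finite prior $\pi$ and a real $T$, and take $S(z)=z^2$. Then $\mmse(\pi,T,\sE)=\EE T(\theta)^2-Q(\pi,\sE)$, and
\[
L_{\sP}(\rho)=\int\frac{c^2}{\bar f}\,d\mu,\qquad L_{\sG}(\rho)=\int c^2\,d\mu .
\]
The bound $\bar f\le b$ gives $L_{\sP}\ge L_{\sG}/b$, and the bound $\bar f\ge a>0$ gives $L_{\sP}\le L_{\sG}/a$. Lemma~\ref{lem:interp} now yields $\sG_{t/b}\preceq_1\sP_t\preceq_1\sG_{t/a}$.

Lemma~\ref{lem:depoisson}, applied to the squared error, gives $\sP_n\preceq_2\sD_n\preceq_2\sP_{n/a}$. Combining the two chains proves the second claim. The left relations did not use $a>0$.
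\end{proof}

\section{Analysis of Testing and Estimation}

\subsection{Proof of Theorem~\ref{thm:transfer}}\label{app:transfer}

We pass from Bayes risks to risk functions by the following form of the minimax theorem.

\begin{lemma}\label{lem:minimax}
Consider a dominated experiment with parameter set $\Omega$ and observation $Y$. Let $\cC$ be a weakly compact convex subset of a separable Banach space $X$. Let $\ell(\omega,\cdot)$ be convex and Lipschitz on $\cC$ for each $\omega$, and let $B:\Omega\to\RR$. Suppose that for every finitely supported distribution $\pi$ on $\Omega$ some measurable $\cC$-valued $g$ satisfies
\[
\sum_\omega\pi_\omega\,\EE_\omega\ell(\omega,g(Y))\le\sum_\omega\pi_\omega B(\omega).
\]
Then a single such $g$ satisfies $\EE_\omega\ell(\omega,g(Y))\le B(\omega)$ for all $\omega\in\Omega$.
\end{lemma}
\begin{proof}
Let $\lambda$ be a dominating probability measure. By Diestel's theorem \cite{Die77}, the $\cC$-valued functions form a weakly compact convex subset of $L^1(\lambda;X)$. On this set $g\mapsto\EE_\omega\ell(\omega,g(Y))$ is convex, and it is norm continuous by dominated convergence. It is therefore weakly lower semicontinuous.

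Fan's theorem \cite{Fan53} states that $\min_g\sup_\pi F=\sup_\pi\min_gF$ when $F(g,\pi)$ is convex and lower semicontinuous in $g$ on a compact convex set and concave in $\pi$ on a convex set. Apply it to $F(g,\pi)=\sum_\omega\pi_\omega[\EE_\omega\ell(\omega,g(Y))-B(\omega)]$.
\end{proof}

Randomized rules with finitely many actions are covered by taking $\cC$ to be a simplex.

For a finitely supported nonnegative measure $\alpha$ on $\Omega$, let $p_\alpha=\sum_\omega\alpha_\omega p_\omega$ be the corresponding mixture of the densities of the observation in $\sE$. For two such measures define
\[
\Lambda_{\sE}(\alpha,\alpha')=\int\frac{p_\alpha p_{\alpha'}}{p_\alpha+p_{\alpha'}} .
\]
After division by the total mass of $\alpha+\alpha'$, this is the mmse of the indicator that the parameter came from $\alpha$. Hence
\begin{equation}\label{eq:Lambda}
\sV\preceq_K\sW\quad\Longrightarrow\quad\Lambda_{\sW}(\alpha,\alpha')\le K\Lambda_{\sV}(\alpha,\alpha').
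\end{equation}
We also have
\begin{equation}\label{eq:min}
\Lambda_{\sE}(\alpha,\alpha')\le\int\min(p_\alpha,p_{\alpha'})\le2\Lambda_{\sE}(\alpha,\alpha'),
\end{equation}
and the middle term is the least error of a test between $\alpha$ and $\alpha'$.

\begin{proof}[Proof of Theorem~\ref{thm:transfer}]
\textbf{Tests. } Let $\pi$ be a finitely supported prior on $H_0\cup H_1$, with restrictions $\alpha$ and $\alpha'$ to $H_0$ and $H_1$. By \eqref{eq:Lambda} and \eqref{eq:min}, the Bayes error in $\sW$ is at most $2K\Lambda_{\sV}(\alpha,\alpha')$. This is at most $2K$ times the $\pi$-average error of $\psi$. Apply Lemma~\ref{lem:minimax} on $H_0\cup H_1$, with $B(\omega)=2K\PP_\omega(\psi\ne i)$ for $\omega\in H_i$.

\vspace{0.2cm}
\textbf{Estimators. } We may discard the parameters at which $\hat T$ has infinite risk. Let $\cC$ be the closed convex hull of the range of $T$. It is weakly compact by Krein's theorem. By Lemma~\ref{lem:minimax}, it suffices to prove the inequality on average over a finitely supported prior $\pi$, with $\hat T'$ equal to the posterior mean in $\sW$. For $p=2$ this follows by applying Definition~\ref{def:order} to each coordinate of $T$ in an orthonormal basis.

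For general $p$, let $\omega\sim\pi$, and let $\omega'$ be an independent draw from the posterior given the observation in $\sW$. By Jensen's inequality, the posterior mean has Bayes risk at most $\EE\|T(\omega')-T(\omega)\|_p^p$. By Fubini's theorem it is enough to prove that, for a real $T$ and a real estimator $\hat T$ in $\sV$,
\begin{equation}\label{eq:scalar}
\EE|D|^p\le20K\cdot3^p\cdot\EE|\hat T-T(\omega)|^p,\qquad\text{where }D=T(\omega')-T(\omega).
\end{equation}

For $r>0$ and $s\in[0,4r)$, define
\[
A=\{\omega:T(\omega)\in s+[0,r)+4r\mathbb Z\},\qquad A'=\{\omega:T(\omega)\in s+[2r,3r)+4r\mathbb Z\}.
\]
Let $\alpha$ and $\alpha'$ be the restrictions of $\pi$ to $A$ and $A'$. The values of $T$ on these two sets differ by at least $r$. So $\hat T$ yields a test between them that errs only if $|\hat T-T(\omega)|\ge r/2$. Using $p_\pi\ge p_\alpha+p_{\alpha'}$, and then \eqref{eq:Lambda} and \eqref{eq:min}, we obtain
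\[
\PP(\omega\in A,\ \omega'\in A')=\int\frac{p_\alpha p_{\alpha'}}{p_\pi}\le\Lambda_{\sW}(\alpha,\alpha')\le K\,\PP\big(|\hat T-T(\omega)|\ge r/2\big),
\]
where the integral refers to $\sW$.

Now let $s$ be uniform on $[0,4r)$. If $\frac32r\le|D|\le\frac52r$, then $D$ modulo $4r$ also lies in $[\frac32r,\frac52r]$. In that case the event $\{\omega\in A,\ \omega'\in A'\}$ occurs for a set of $s$ of length at least $r/2$. Therefore
\[
\PP\big(\tfrac32r\le|D|\le\tfrac52r\big)\le8K\,\PP\big(|\hat T-T(\omega)|\ge r/2\big).
\]
Integrating against $pr^{p-1}dr$ gives
\[
\big[(2/3)^p-(2/5)^p\big]\,\EE|D|^p\le8K\cdot2^p\cdot\EE|\hat T-T(\omega)|^p .
\]
Since $(2/3)^p-(2/5)^p\ge\frac25(2/3)^p$ for $p\ge1$, this proves \eqref{eq:scalar}.
\end{proof}

\subsection{Proofs of Corollaries~\ref{cor:lfht}--\ref{cor:isometry} and Proposition~\ref{prop:counter}}\label{app:cor}

\begin{proof}[Proof of Corollary~\ref{cor:lfht}]
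A majority vote over $35$ independent repetitions reduces the error from $1/4$ to at most $e^{-35/8}<1/64$, by Hoeffding's inequality. By Theorem~\ref{thm:compare} and \eqref{eq:tensor}, we can change the model of the $r$ samples one at a time, with total constant $K=2^r\le8$. Theorem~\ref{thm:transfer}(a) then gives a test with error at most $16/64=1/4$. This proves (a) and (b). The bounds on $n_\est$ follow from Theorem~\ref{thm:transfer}(b) with $p=2$, $K=2$ and $T(f)=f$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:convex}]
The class $\cF'=\{(1+f)/2:f\in\cF\}$ is contained in $\cF$ and bounded below by $1/2$. By Corollary~\ref{cor:lfht}(b), the sizes $(140n_i)$ are feasible for $\cF'$ in the Gaussian model at separation $\epsilon/2$. The map $f\mapsto(1+f)/2$ halves distances and fixes the density $1$. Moreover, $\sG_{4t}$ at $(1+f)/2$ is an invertible affine image of $\sG_t$ at $f$. So $(35n_i)$ is feasible for $\cF$ at separation $\epsilon$.
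\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:isometry}]
Fix $f_*\in\cF$. In $\sG_t$, the log-likelihood ratios against $f_*$ are jointly Gaussian. Their law under each parameter is determined by the numbers $t\langle f-f_*,g-f_*\rangle$, and hence by the numbers $t\|f-g\|_2^2$. So $\sG_t$ at $f$ and $\sG_{t/\lambda^2}$ at $\iota f$ have the same mmse for every finite prior and every $T$.

With $n'=\lceil bn/(a\lambda)^2\rceil$, two applications of Theorem~\ref{thm:compare} show that $\sD_n$ at $f$ and $\sD_{n'}$ at $\iota f$ are related by $\preceq_4$. Apply Theorem~\ref{thm:transfer}(a).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:counter}]
In $\sD_1$, output the sample itself. The experiment $\sG_t$ is equivalent to observing $Y_i=u\sigma_i+Z_i$ for $i\in[k]$, where $u=\frac12\sqrt{t/k}$. Under the uniform prior on $\sigma$ we have $\EE[\sigma_i\mid Y]=\tanh(uY_i)$. The best success probability is therefore
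\[
\tfrac12+\tfrac12\EE\max_i|\tanh(uY_i)|\le\tfrac12+\tfrac12u\big(u+\sqrt{2\log(2k)}\big).
\]
This is at least $5/8$ only if $u^2\gtrsim1/\log(2k)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:metric}}\label{app:metric}

Suppose that $\sV\preceq_1\sW$. We first recall why this implies the less noisy property. Let $(U,\theta)$ take finitely many values, and let the observation $Y$ depend on this pair only through $\theta$. Let $\alpha_u$ and $\alpha_u'$ be the joint laws of $\theta$ with the events $\{U=u\}$ and $\{U\ne u\}$, regarded as measures on the parameter set. Since $\int_0^1\frac{xy}{x+\lambda y}\,d\lambda=x\log\frac{x+y}x$, the conditional entropy equals
\[
H(U\mid Y)=\sum_u\int_0^1\Lambda(\alpha_u,\lambda\alpha_u')\,\frac{d\lambda}\lambda .
\]
By \eqref{eq:Lambda}, it follows that
\begin{equation}\label{eq:lessnoisy}
I(U;Y_{\sV})\le I(U;Y_{\sW}).
\end{equation}

\begin{lemma}\label{lem:halve}
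In the setting of Theorem~\ref{thm:metric}, let $\sV\preceq_1\sW$ be dominated experiments on $\cF$. If an estimator in $\sV$ has risk at most $\epsilon'$ at every $f$, then $R(\sW^{\otimes J})\le2\epsilon+2J\epsilon'$.
\end{lemma}
\begin{proof}
Let $\mathcal A\subseteq T(\cF)$ be the $\epsilon$-net. By Lemma~\ref{lem:minimax} it suffices to bound the Bayes risk for a finitely supported prior, using a rule with values in $\mathcal A$. Let $\theta$ be drawn from this prior, and write $T=T(\theta)$. Let $Y_1,\dots,Y_J$ be the observations from $\sW^{\otimes J}$, and put $Y^j=(Y_1,\dots,Y_j)$.

We construct $\mathcal A$-valued variables $U_0,\dots,U_J$, each generated from $(\theta,Y^j)$ and auxiliary randomness, such that
\begin{equation}\label{eq:induct}
I_j:=I(U_j;\theta\mid Y^j)\le2^{-j}\log N\qquad\text{and}\qquad\EE\,d(U_j,T)\le\epsilon+2j\epsilon' .
\end{equation}
Let $U_0$ be a point of $\mathcal A$ nearest to $T$. Suppose that $U_j$ has been constructed. Given $(\theta,Y^j)$ it is independent of $Y_{j+1}$, so the chain rule gives
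\[
I_j=I(U_j;Y_{j+1}\mid Y^j)+I(U_j;\theta\mid Y^{j+1}).
\]
If the second term is at most $I_j/2$, put $U_{j+1}=U_j$.

Otherwise the first term is at most $I_j/2$. Let $\hat T$ be the given estimator, applied to a fresh observation from $\sV$. Applying \eqref{eq:lessnoisy} conditionally on $Y^j$, and then the data processing inequality, gives $I(U_j;\hat T\mid Y^j)\le I_j/2$. Draw $U_{j+1}$, with fresh randomness, from the conditional law of $U_j$ given $(\hat T,Y^j)$. Then $(U_{j+1},\hat T,Y^j)$ has the same law as $(U_j,\hat T,Y^j)$. Also, $U_{j+1}$ is independent of $(\theta,Y_{j+1})$ given $(\hat T,Y^j)$. Therefore
\[
I_{j+1}\le I(U_{j+1};\theta,Y_{j+1}\mid Y^j)\le I(U_{j+1};\hat T\mid Y^j)\le I_j/2
\]
and
\[
\EE\,d(U_{j+1},T)\le\EE\,d(U_{j+1},\hat T)+\epsilon'=\EE\,d(U_j,\hat T)+\epsilon'\le\EE\,d(U_j,T)+2\epsilon' .
\]
This establishes \eqref{eq:induct}.

The rule outputs a draw $\tilde U$ from the conditional law of $U_J$ given $Y^J$. By Pinsker's inequality, the laws of $(\theta,\tilde U)$ and $(\theta,U_J)$ are within $\sqrt{I_J/2}$ in total variation. Hence
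\[
\EE\,d(\tilde U,T)\le\epsilon+2J\epsilon'+\Delta\sqrt{2^{-J}\log N}\le2\epsilon+2J\epsilon'.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:metric}]
Suppose that $R(\sG_{n/b})<\epsilon$. Lemma~\ref{lem:halve}, with $\sV=\sG_{n/b}$, $\sW=\sP_n$ and $\epsilon'=\epsilon$, gives $R(\sP_{Jn})\le2(J+1)\epsilon$. Lemma~\ref{lem:depoisson}(a) then gives $R(\sD_{Jn})\le4(J+1)\epsilon$.

Suppose that $R(\sD_n)<\epsilon$. Then $R(\sP_{n/a})<2\epsilon$ by Lemma~\ref{lem:depoisson}(b). Lemma~\ref{lem:halve}, with $\sV=\sP_{n/a}$, $\sW=\sG_{n/a^2}$ and $\epsilon'=2\epsilon$, gives $R(\sG_{Jn/a^2})\le(4J+2)\epsilon$.
\end{proof}

\section{Analysis of Problems with Finitely Many Actions}

\subsection{Proof of Theorem~\ref{thm:finite}}\label{app:finite}

Put $w=(b-a)/(2a)$, $\beta=\gamma/w$ and $\delta=(\log M)/\beta$, so that $\delta$ is the bound claimed in the theorem. Let
\[
S(z)=\frac1\beta\log\sum_{j=1}^Me^{\beta z_j}.
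\]
Then $\max_jz_j\le S(z)\le\max_jz_j+\delta$. Also $\nabla^2S(z)[v,v]=\beta\Var_{q(z)}(v)$, where $q(z)$ is the distribution on $[M]$ with weights proportional to $e^{\beta z_j}$.

\vspace{0.2cm}
\textbf{First Part: Bayes Risks. } Fix a finite prior $\pi$ and a map $T:\Theta\to[0,1]^M$. For any $\rho$, the coordinate $c_j(x)$ is the covariance between a variable in $[0,1]$ and a variable in $[a,b]$. Hence $|c_j(x)|\le(b-a)/4$, and the vector $v=c(x)/\bar f(x)$ satisfies $\max_jv_j-\min_jv_j\le w$.

For $s\in[0,1]$, each weight of $q(z+sv)$ is therefore within a factor $e^{\beta w}=e^\gamma$ of the corresponding weight of $q(z)$. Since $\Var_q(v)=\min_m\sum_jq_j(v_j-m)^2$, it follows that
\[
e^{-\gamma}\,\nabla^2S(z)[v,v]\le\nabla^2S(z+sv)[v,v]\le e^\gamma\,\nabla^2S(z)[v,v].
\]
By Taylor's formula, the integrand of $L_{\sP}(\rho)$ equals $\bar f\int_0^1(1-s)\nabla^2S(z+sv)[v,v]\,ds$. It is thus within a factor $e^\gamma$ of $\nabla^2S(z)[c,c]/(2\bar f)$. As $a\le\bar f\le b$, we obtain
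\[
\frac{e^{-\gamma}}b\,L_{\sG}(\rho)\le L_{\sP}(\rho)\le\frac{e^\gamma}a\,L_{\sG}(\rho).
\]
Lemma~\ref{lem:interp} gives $Q(\pi,\sV)\le Q(\pi,\sW)$ for both pairs $(\sV,\sW)$ in the theorem. Consequently
\begin{equation}\label{eq:gain}
\EE\max_j\EE[T_j(\theta)\mid Y_{\sV}]\le\EE\max_j\EE[T_j(\theta)\mid Y_{\sW}]+\delta .
\end{equation}

\vspace{0.2cm}
\textbf{Second Part: Total Variation. } Let $\Omega$ be the set of pairs $(f,A)$ with $f\in\cF$ and $A\subseteq[M]$, where the observation depends only on $f$. Let the loss of action $j$ be $\mathbf 1\{j\notin A\}$, and put $B(f,A)=\PP_f(\psi\notin A)+\delta$.

Apply \eqref{eq:gain} with $T_j(f,A)=\mathbf 1\{j\in A\}$. It shows that, under every finitely supported prior on $\Omega$, the Bayes risk in $\sW$ is at most the average of $B$. By Lemma~\ref{lem:minimax}, some rule $\psi'$ in $\sW$ satisfies
\[
\PP_f(\psi'\notin A)\le\PP_f(\psi\notin A)+\delta\qquad\text{for all }f\in\cF\text{ and }A\subseteq[M].
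\]
This is the claimed bound in total variation. \qed

\subsection{Proof of Corollary~\ref{cor:compact}}\label{app:compact}

Choose $\gamma>0$ with $e^\gamma<1+\delta/3$. Let $\eta$ be so small that
\[
\frac{e^\gamma}{1-\eta}\le1+\frac\delta3\qquad\text{and}\qquad\frac{\eta\log M}{(1-\eta)\gamma}\le\frac\delta4 .
\]
For $f_0\in\cF$ let $\cF_{f_0}=\{f\in\cF:|f/f_0-1|\le\eta\}$. We apply Theorem~\ref{thm:finite} to this class, with reference measure $f_0\,d\mu$ and bounds $1\pm\eta$. It transfers rules with error at most $\delta/4$, uniformly on $\cF_{f_0}$, at the cost of a factor at most $1+\delta/3$ in sample size.

\vspace{0.2cm}
\textbf{Lower Bound. } Let $t=(1+\delta/3)n$. For large $n$ we have $\PP(\Poi(t)<n)\le\delta/4$. So a rule in $\sD_n$ can be run in $\sP_t$ with additional risk at most $\delta/4$. Since $(1+\delta/3)t\le(1+\delta)n$, it can then be transferred to $\sG^{f_0}_{(1+\delta)n}$ with a further loss of at most $\delta/4$ on $\cF_{f_0}$. This holds for every $f_0$, so $R^{\mathrm{loc}}_{(1+\delta)n}(\eta)\le R_n+\delta$.

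\vspace{0.2cm}
\textbf{Upper Bound. } The closure of $\cF$ in $L^\infty(\mu)$ is compact. Hence there is $\tau>0$ such that $\|f-g\|_1\le\tau$ implies $\|f-g\|_\infty\le a\eta$ for $f,g\in\cF$. The class is also totally bounded in $L^1(\mu)$. By \cite{Yat85}, a minimum distance estimator over a finite net then uses a fixed number $n_1$ of samples and returns $f_0\in\cF$ with $\|f-f_0\|_1\le\tau$, with probability at least $1-\delta/4$ uniformly in $f$. On this event $f\in\cF_{f_0}$.

For each point $f_0$ of the net, choose a rule in $\sG^{f_0}_{(1-\delta)n}$ whose risk on $\cF_{f_0}$ is at most $R^{\mathrm{loc}}_{(1-\delta)n}(\eta)+\delta/4$. Let $t=(1-\delta/3)n$. Since $(1+\delta/3)(1-\delta)n\le t$, this rule can be transferred to $\sP_t$ with a loss of at most $\delta/4$. For large $n$ we have $\PP(\Poi(t)>n-n_1)\le\delta/4$, so the remaining $n-n_1$ samples simulate $\sP_t$ except with probability $\delta/4$. The four errors add up to $\delta$. None of the conditions on $n$ involves the loss $\ell$. \qed

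\end{document}
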